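\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\def\d{\mathrm{d}}
\def\e{\mathrm{e}}
\def\CH{\mathcal{CH}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\bk{\bar\kappa}

\begin{document}

\title{Monodromy conditions for blow-up at Cauchy horizons:
Reissner--Nordstr\"om--de Sitter black holes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the wave equation with smooth initial data on subextremal
Reissner--Nordstr\"om--de Sitter black holes. For every value of the mass, charge and
positive cosmological constant, we prove that the gradient of a generic solution is
unbounded near each point of the Cauchy horizon. This is the Lipschitz version of linear
strong cosmic censorship. We also prove that the regularity given by Hintz and Vasy in
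terms of the spectral gap is optimal outside countably many explicit algebraic curves of
parameters. Both proofs use the fact that a quasinormal mode can be smooth at the Cauchy
horizon only if its radial equation has a triangularizable differential Galois group.
As an example we treat black holes with almost equal mass and charge, where such smooth
modes do occur.
\end{abstract}

\section{Introduction}

Initial data do not determine a spacetime beyond a Cauchy horizon, and strong cosmic
censorship predicts that generic perturbations become singular there \cite{P68}.
For zero cosmological constant the blow-up is known for linear waves \cite{LO17},
and there are recent nonlinear results \cite{G26,LS26}. For a positive cosmological
constant, waves decay exponentially outside the black hole, and this decay competes with
the blue-shift inside.

Hintz and Vasy \cite{HV17} proved that waves with smooth data lie in $H^s$ at the
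Cauchy horizon for $s<\frac12+\beta$, where $\beta$ is the spectral gap divided by the
surface gravity of that horizon. Cardoso \textit{et al.}\ \cite{CCDHJ18} computed
$\beta$ numerically for Reissner--Nordstr\"om--de Sitter black holes; see also
\cite{DRS18}. Near extremality they found $\beta>\frac12$, so the $H^1$ version of the
conjecture is expected to fail. Their values stay below $1$ and approach $1$ in the
extremal limit. Hintz \cite{H25} established the leading-order behavior of the relevant
modes in this limit, which does not decide whether $\beta<1$. Dafermos and
Shlapentokh-Rothman \cite{DS18} proved blow-up for all parameters, but with rough data.

To our knowledge two questions about smooth data have remained open.
Is the gradient of a generic wave unbounded for \emph{all} parameters?
Is $\frac12+\beta$ the true regularity? The second is usually answered by supposing
that the singular part of a mode does not vanish (see, e.g., Section~IV of
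\cite{DERS18}), an assumption examined numerically and by WKB methods in \cite{M21}.

Here we consider
\begin{equation}
\Box_g\psi=0,\quad g=-f\,\d t^2+\frac{\d r^2}{f}+r^2g_{S^2},\quad
f=1-\frac{2M}{r}+\frac{Q^2}{r^2}-H^2r^2,
\label{eqn:wave}
\end{equation}
with $M,Q,H>0$ and cosmological constant $3H^2$, under the following assumptions.
\begin{enumerate}
\item[\bf(A1)]
The function $f$ has four simple zeros $r_n<0<r_-<r_+<r_c$.
\item[\bf(A2)]
The Cauchy data belong to the Fr\'echet space $\mathcal S$ of smooth data on a compact,
spherically symmetric spacelike hypersurface. It starts at a sphere with
$r_-<r<r_+$ and crosses the future event and cosmological horizons.
\end{enumerate}
Put $\kappa_j=\frac12|f'(r_j)|$, $\d r_*=\d r/f$ and $u=t-r_*$. In the coordinates
$(u,r)$ the metric extends across $r=r_-$. We write $\CH$ for the part
$\{r=r_-,\ u>u_1\}$ of this Cauchy horizon which bounds the domain of dependence of the
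data. Function spaces near $\CH$ refer to the side $r>r_-$.

A \emph{mode} is a nonzero solution $\e^{-\gamma t}R(r)\Theta_\ell$ of
\eqref{eqn:wave}, where $\gamma\in\mathbb C\setminus\{0\}$ and $\Theta_\ell$ is a
spherical harmonic of degree $\ell$, such that $\e^{\gamma r_*}R$ is holomorphic at $r_+$
and $\e^{-\gamma r_*}R$ is holomorphic at $r_c$. It continues smoothly to $r>r_-$.
The \emph{spectral gap} $\alpha$ is the infimum of $\Re\gamma$ over all modes, and it is
positive \cite{HV17}. We introduce one more condition.
\begin{enumerate}
\item[\bf(C)]
The mode is smooth at $\CH$, i.e., $\e^{-\gamma r_*}R$ is holomorphic at $r_-$.
\end{enumerate}
A mode violating (C) is called \emph{singular}. Let $\alpha_*$ be the infimum of
$\Re\gamma$ over singular modes, and set $\beta=\alpha/\kappa_-$ and
$\beta_*=\alpha_*/\kappa_-$. Our results, proved in Section~4, are the following.

\begin{thm}
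\label{thm:main}
Under (A1) we have $\beta\le\beta_*<1$. For a residual set of data in $\mathcal S$
and every $b\in(\beta_*,1]$, the solution lies neither in $C^{0,b}$ nor in
$H^{1/2+b}$ near any point of $\CH$. In particular, its gradient is unbounded near
every point of $\CH$.
\end{thm}

\begin{thm}
\label{thm:sharp}
Outside a countable union of proper algebraic curves in the plane of ratios
$r_-:r_+:r_c$, we have $\beta_*=\beta$. There the supremum of those $s$ for which a
generic solution is in $H^s$ near a point of $\CH$ equals $\frac12+\beta$.
\end{thm}

The curves are given explicitly in Section~3.2. On them we obtain only the bounds
$\frac12+\beta$ and $\frac12+\beta_*$ for the supremum. Theorem~\ref{thm:main} has no
exceptions. We make no claim about the nonlinear problem.

The key idea comes from Bl\'azquez-Sanz and Yagasaki \cite{BY10}. In their work on
homoclinic bifurcations, a solution with prescribed behavior at the regular singular
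points of a linear equation is a common eigenvector of the monodromy matrices. The
differential Galois group is then triangularizable, and an analytic condition becomes an
algebraic one. We apply this to condition (C). We also use the global monodromy relation
to locate modes by an estimate on the interval $(r_n,r_-)$, which lies behind the Cauchy
horizon. For earlier uses of monodromy and Heun equations in black hole problems,
see \cite{CT22,CLMR13,NMLC19}.

The paper is organized as follows. Section~2 reduces blow-up to the existence of a
singular mode and constructs modes at the photon sphere. Section~3 contains the monodromy
arguments, Section~4 the proofs of the theorems, and Section~5 an example.
Some elementary estimates are deferred to Appendix~A.

\section{Mode analyses}

Set $\Delta=r^2f/H^2$, $\lambda=\ell(\ell+1)$, $\mu=\lambda/H^2$, $k=\gamma/H^2$ and
$k_j=\kappa_j/H^2$. The radial equation is
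\begin{equation}
(\Delta R')'=\Bigl(\frac{k^2r^4}{\Delta}+\mu\Bigr)R.
\label{eqn:rad}
\end{equation}
Its exponents at $r_j$ are $\pm\nu_j/2$, where $\nu_j=\gamma/\kappa_j$. We have
\[
\frac{2kr^2}{\Delta}=\frac{\nu_n}{r-r_n}-\frac{\nu_-}{r-r_-}
+\frac{\nu_+}{r-r_+}-\frac{\nu_c}{r-r_c}.
\]
The residues sum to zero, so we may define $\bk$ by
\begin{equation}
\frac1{\bk}=\frac1{\kappa_-}+\frac1{\kappa_c}=\frac1{\kappa_+}+\frac1{\kappa_n}.
\label{eqn:sum}
\end{equation}
A mode is a solution of the form $|r-r_j|^{-\nu_j/2}\times(\text{holomorphic})$ at both
$r_+$ and $r_c$. Condition (C) requires the same form at $r_-$.

\subsection{Singular modes and blow-up}

\begin{lem}
\label{lem:blow}
Suppose that there is a singular mode with $0<\Re\nu_-<b\le1$. Then for a residual set
of data the solution lies neither in $C^{0,b}$ nor in $H^{1/2+b}$ near any point of $\CH$.
\end{lem}

\begin{proof}
Let $x=r-r_-$. Near $\CH$ the mode equals
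$\e^{-\gamma u}\Theta_\ell\,(w_1(x)+x^{\nu_-}w_2(x))$ with $w_1,w_2$ holomorphic and
$w_2(0)\ne0$. Fix a small open set $U\subset\CH$. Choose $\phi\in C_c^\infty(1,2)$ with
$\int\phi=\int x\phi=0$ and $\int x^{\nu_-}\phi\neq0$, and $\phi_U\in C_c^\infty(U)$
with $\int\e^{-\gamma u}\Theta_\ell\phi_U\ne0$. The functionals
\[
L_h(\psi)=h^{-1-b}\int\psi\,\phi(x/h)\,\phi_U
\]
are continuous on $\mathcal S$. They stay bounded as $h\to0$ if $\psi\in C^{0,b}$ near $U$.
They also stay bounded if $\psi\in H^{1/2+b}$, because
$\|\phi(\cdot/h)\|_{H^{-1/2-b}}=O(h^{1+b})$. On the mode, $|L_h|$ is of exact order
$h^{\Re\nu_--b}$, which is unbounded. By the Banach--Steinhaus theorem they are bounded
only on a meagre set. We let $U$ run through a countable base.
\end{proof}

\subsection{Modes at the photon sphere}

As a function of $z=1/r$, the potential $V=f/r^2=Q^2z^4-2Mz^3+z^2-H^2$ has a single
critical point $z_0$ in $(1/r_c,1/r_+)$, a nondegenerate maximum. Put $V_0=V(z_0)$ and
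$\gamma_L=(-V_0V_{zz}(z_0)/2)^{1/2}$. The next lemma is a variant of the complex scaling
argument of \cite{SZ97}, and we include its proof for completeness.

\begin{lem}
\label{lem:ps}
For large $\ell$ there are modes with
$\gamma=\frac12\gamma_L+i\sqrt{\lambda V_0}+o(1)$.
\end{lem}

\begin{proof}
Let $x=r_*$ vanish at $z_0$. Put $m=\sqrt\lambda$, $P=V_0-V$, $U=ff'/r$ and
$\gamma=i(\lambda V_0+mc)^{1/2}$. Then $\Phi=rR$ satisfies
$\Phi_{xx}+(m^2P+mc-U)\Phi=0$. Since $\d z/\d x=-V$, we have $P=b^2x^2+O(x^3)$ with
$b=\gamma_L\sqrt{V_0}$, and $xP_x\ge0$ on $\mathbb R$.

The coefficients are holomorphic near $\mathbb R$. Near the two ends they are
holomorphic functions of $\e^{2\kappa_+x}$ and $\e^{-2\kappa_cx}$. The derivative of
$\Im(\e^{i\delta}P(\e^{i\delta}t))$ at $\delta=0$ is $P+tP_x\ge P$, and its second
$\delta$-derivative is $O(\min(t^2,1))$. Hence for a small fixed $\delta>0$ this
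imaginary part is at least $c_0\min(t^2,1)$ with $c_0>0$.

On the line $x=\e^{i\delta}s/\sqrt m$ the equation reads
$T_m\Phi=i\e^{i\delta}c\,\Phi$, where
\[
T_m=-i\e^{-i\delta}\partial_s^2-i\e^{i\delta}(mP-U/m),
\]
and
\[
\Re\langle(T_m+1)\Phi,\Phi\rangle\ge
c_1\int\bigl(|\Phi_s|^2+(1+\min(s^2,m))|\Phi|^2\bigr)\d s .
\]
Thus, if $f_m\rightharpoonup f_\infty$ in $L^2$, then $(T_m+1)^{-1}f_m$ is precompact.
Its only limit point is $(T_\infty+1)^{-1}f_\infty$, where
$T_\infty=-i\e^{-i\delta}\partial_s^2-i\e^{3i\delta}b^2s^2$. As $T_\infty$ has compact
resolvent, the resolvents converge in norm.

The operator $T_\infty$ has the eigenvalue $\e^{i\delta}b$, with eigenfunction
$\exp(i\e^{2i\delta}bs^2/2)$. So $T_m$ has eigenvalues with $c\to-ib$
(Chapter~IV of \cite{K76}). For large $m$ the Frobenius solutions which decay at the two
ends of the rotated line are those asymptotic to $\e^{\pm\gamma x}$ as
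$\Re x\to\pm\infty$. The eigenfunction therefore continues to a mode.
\end{proof}

The following alternative is proved in Appendix~A.1.

\begin{lem}
\label{lem:alt}
We always have $\kappa_+<\kappa_-$ and $\kappa_c<\kappa_n$. Moreover:
\begin{enumerate}
\item[(i)]
If $\kappa_-\ge2\kappa_+$, then $\gamma_L<4\kappa_+\le2\kappa_-$.
\item[(ii)]
If $\gamma_L\ge2\kappa_-$, then $\kappa_-Q<0.0896$. If also $\kappa_c<\kappa_-$,
then $6r_+<r_c$.
\end{enumerate}
\end{lem}

\section{Differential Galois theory and monodromy}

\subsection{Modes satisfying condition (C)}

The point $r=\infty$ has trivial monodromy. Indeed, with $z=1/r$ and $D=z^4\Delta$,
Eq.~\eqref{eqn:rad} becomes
\[
DR_{zz}+(D_z-2D/z)R_z=(k^2/D+\mu)R.
\]
The exponents are $0$ and $3$, and no logarithm occurs because $D=-1+O(z^2)$.
In particular the equation is Fuchsian, so its differential Galois group over
$\mathbb C(r)$ is the Zariski closure of its monodromy group (Theorem~5.8 of \cite{VS03}).

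\begin{thm}
\label{thm:gal}
Suppose that a mode satisfies (C). Then the differential Galois group of
\eqref{eqn:rad} is triangularizable. Moreover, for some integer $n\ge1$ and some
polynomial $P$ of degree $n$ or $n-3$, one of the following holds:
\begin{enumerate}
\item[(I)]
$\gamma=n\kappa_+$ and $R=\e^{\gamma r_*}P(r)/(r-r_+)^n$;
\item[(II)]
$\gamma=n\bk$ and $R=\Pi_0P$, where $\Pi_0=\prod_j|r-r_j|^{-\nu_j/2}$.
\end{enumerate}
\end{thm}

\begin{proof}
The function $R'/R$ is meromorphic near $[r_-,r_c]$. Hence $R$ is a common eigenvector of
the monodromy matrices around $r_-,r_+,r_c$ and $\infty$. These loops generate the
fundamental group, which proves the first claim.

It follows that $R$ is also an eigenvector at $r_n$, where its exponent is
$\pm\nu_n/2$. Thus
\[
R=|r-r_n|^{\pm\nu_n/2}\prod_{j\ne n}|r-r_j|^{-\nu_j/2}P(r)
\]
with $P$ a polynomial. By \eqref{eqn:sum} the prefactor behaves at infinity like
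$r^{-\nu_+}$ for the upper sign, and like $r^{-\gamma/\bk}$ for the lower sign.
Comparison with the behaviors $r^0$ and $r^{-3}$ gives (I) and (II).
\end{proof}

\subsection{Polynomial solutions}

Put $\sigma=r_-+r_c$ and
\[
\eta=\frac{r_+|r_n|-r_-r_c}{\sigma^2},\quad
\tilde\eta=\frac{r_+|r_n|+r_-r_c}{\sigma^2},\quad
\zeta=\frac{\tilde\eta^2}{\eta},\quad y=\zeta-1 .
\]
Then $0<\eta<\tilde\eta<\zeta$ and $H^{-2}=\sigma^2(1+\eta)$. In the variable
$x=r/\sigma$ we have $\Delta=-\sigma^4p_1p_2$, where
\[
p_1=x^2+x-\tfrac12(\tilde\eta+\eta),\quad p_2=x^2-x+\tfrac12(\tilde\eta-\eta).
\]
With $s_1=-\frac12(\zeta+\tilde\eta)$ and $s_2=\frac12(\zeta-\tilde\eta)$ one checks that
$(x-s_1)p_2-(x-s_2)p_1=-(2-\zeta)x^2$. Taking residues, we obtain
\begin{equation}
\frac{2\bk}{H^2}=\sigma(2-\zeta),\qquad
\frac{2\bk}{\kappa_-}=1-\frac{\tilde\eta-y}{\sqrt{1-2\tilde\eta+2\eta}} .
\label{eqn:kbar}
\end{equation}
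In particular $\zeta<2$. For $\gamma=n\bk$ the substitution $R=\Pi_0P$ gives
$\mathcal L_nP=(1+\eta)\lambda P$, where
\begin{align*}
\mathcal L_nP&=-(p_1p_2P_x)_x+nBP_x+\bigl[\tfrac n2B_x-n^2(x-s_1)(x-s_2)\bigr]P,\\
B&=2x^3+\tilde\eta x^2-(\eta+\zeta)x+\tfrac12\tilde\eta(\zeta-\eta).
\end{align*}

Let $\mathcal D_n(\lambda)$ be the determinant of $\mathcal L_n-(1+\eta)\lambda$ on
polynomials of degree at most $n$, with terms of higher degree discarded.
In case (II) we have $\mathcal D_n(\lambda)=0$. The determinant is a rational function of
$r_-:r_+:r_c$. As $\eta\to0$ with $\zeta\in(0,2)$ fixed, the matrix of $\mathcal L_n$
becomes triangular with diagonal entries $(m-n\zeta/2)(m+1-n\zeta/2)$, $0\le m\le n$.
These are not constant in $\zeta$. Hence
\begin{equation}
\mathcal D_n(\ell(\ell+1))=0,\quad n\ge2,\ \ell\ge0,
\label{eqn:curves}
\end{equation}
defines countably many proper algebraic curves.

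For $n=2$, an eigenpolynomial of degree two must lie in the span of $x^2-\tilde\eta x$
and $1$. On this span $\mathcal L_2$ has the matrix
$\left(\begin{smallmatrix}T&2\\N&c\end{smallmatrix}\right)$, where
\begin{gather*}
c=y(1+y)-\eta(2+y),\quad T=2+2\eta-4y+c,\\
N=\eta\bigl[\tfrac12+(\eta-y)(\tfrac12+y)\bigr].
\end{gather*}
We write
\[
\chi(\lambda)=((1+\eta)\lambda-T)((1+\eta)\lambda-c)-2N .
\]

\begin{cor}
\label{cor:low}
Modes with non-real $\gamma$, and modes with $\gamma=\kappa_+$ or $\bk$ and no other
representation in Theorem~\ref{thm:gal}, are singular. More precisely, $n=1$ is impossible
in both (I) and (II). A mode with $0<\gamma<\min(2\kappa_+,3\bk)$ is singular unless
$\gamma=2\bk$ and $\chi(\lambda)=0$.
\end{cor}

\begin{proof}
Only the case $n=1$ needs an argument. In case (I) the function
$w=\e^{-\gamma r_*}R=1+b/(r-r_+)$ solves $(\Delta w')'+2kr^2w'+(2kr-\mu)w=0$.
Expansion at infinity gives $b=-k$ and $\mu=-2kr_+<0$, which is impossible.
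In case (II) we find $P=x-\tilde\eta/2$ and
$\lambda=(2-\zeta)(4-\zeta+\eta)/(4+4\eta)$. This lies in $(0,2)$, so it is not of the
form $\ell(\ell+1)$.
\end{proof}

\subsection{A trace identity}

Let $\gamma>0$ and $a_j=\pi\nu_j$, and let $(r_i,r_j)$ be either $(r_+,r_c)$ or
$(r_n,r_-)$. On this interval $\Delta>0$. Let $R_i^\pm$ and $R_j^\pm$ be the Frobenius
solutions with exponents $\pm\nu/2$ at the two ends, normalized so that $R^+R^-\to1$ at
the respective end. Define
\[
W(R_1,R_2)=\Delta(R_1R_2'-R_1'R_2),\quad W_{\pm\pm}=W(R_i^\pm,R_j^\pm),\quad
c_{ij}=\frac{\sin a_i\sin a_j}{2k^2r_i^2r_j^2}.
\]
By \eqref{eqn:rad} the solutions $R_i^+$ and $R_j^+$ are positive and monotone, so that
$W_{++}<0$.

Let $M_j\in\mathrm{SL}_2(\mathbb C)$ be the monodromy matrices. Since the monodromy at
infinity is trivial,
\[
\mathcal T:=\tfrac12\operatorname{tr}(M_+M_c)=\tfrac12\operatorname{tr}(M_nM_-).
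\]
This is an entire function of $\gamma$. The vectors $R_j^\pm$ diagonalize $M_j$ with
eigenvalues $\e^{\pm ia_j}$, and Pl\"ucker's identity gives
$W_{+-}W_{-+}-W_{++}W_{--}=4k^2r_i^2r_j^2$. Therefore, on either interval,
\begin{equation}
\mathcal T=\cos(a_i+a_j)-c_{ij}W_{++}W_{--}=\cos(a_i-a_j)-c_{ij}W_{+-}W_{-+}.
\label{eqn:tr}
\end{equation}
At integer $\nu_i$ or $\nu_j$ these formulas are understood as limits.

By \eqref{eqn:sum} we have $a_+-a_c=a_--a_n$. Hence
$X_\ell(\gamma)=\mathcal T-\cos(a_+-a_c)$ equals $-c_{ij}W_{+-}W_{-+}$ on
\emph{both} intervals. We set
\begin{equation}
Y_\ell(\gamma)=\mathcal T-\cos(a_++a_c)=X_\ell(\gamma)+2\sin a_+\sin a_c .
\label{eqn:Y}
\end{equation}

\begin{lem}
\label{lem:zero}
If $\gamma>0$ and $Y_\ell(\gamma)=0$, then there is a mode with these $\gamma$ and $\ell$.
\end{lem}

\begin{proof}
The solutions $\sin a_+\,R_+^-$ and $\sin a_c\,R_c^-$ extend holomorphically across
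integer values of $\nu_+$ and $\nu_c$, and they keep the form required of a mode at the
respective end. By \eqref{eqn:tr} their Wronskian vanishes. If both are nonzero, we have
a mode. If one is zero, then its exponent difference is an integer and no logarithm
occurs. Every solution then has the required form at that end, and we again have a mode.
\end{proof}

To determine the sign of $X_\ell$, let $F$ be $\e^{\gamma r_*}$ times a positive analytic
function on $[r_i,r_j]$. Define $q_\mp$ as the value of $\mu$, depending on $r$, for which
$F^{\pm1}$ satisfies \eqref{eqn:rad}. Write $R_i^+=Fw_i$ and $R_j^+=w_j/F$ with
$w_i(r_i)=w_j(r_j)=1$. Then
\begin{equation}
(F^2\Delta w_i')'=(\mu-q_-)F^2w_i,\quad
(F^{-2}\Delta w_j')'=(\mu-q_+)F^{-2}w_j .
\label{eqn:w}
\end{equation}
The functions $w_i,w_j$ are positive on $[r_i,r_j]$, and evaluation at the two ends gives
\begin{equation}
-W_{++}=2kr_j^2w_i(r_j)=2kr_i^2w_j(r_i).
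\label{eqn:W}
\end{equation}

\begin{lem}
\label{lem:int}
If $\nu_i,\nu_j<1$, then $X_\ell=-c_{ij}IJ$, where
\[
I=\int_{r_i}^{r_j}(\mu-q_-)F^2w_i\,\d r,\quad
J=\int_{r_i}^{r_j}(\mu-q_+)F^{-2}w_j\,\d r .
\]
As $\nu_i\uparrow1$ we have
$\sin a_i\,J\to\pi(\mu-q_+(r_i))\,w_j(r_i)\lim_{r\to r_i}(r-r_i)F^{-2}$.
The corresponding statement holds for $\sin a_j\,I$ as $\nu_j\uparrow1$.
\end{lem}

\begin{proof}
We evaluate $W_{+-}$ at $r_j$, where $F^2\Delta\to0$. This gives
$W_{+-}=-\lim F^2\Delta w_i'=-I$ by \eqref{eqn:w}. Similarly $W_{-+}=-J$.
The first Frobenius coefficient of $FR_i^-$ is $(\mu-q_+(r_i))/(2r_i^2(k_i-k))$.
Its pole at $\nu_i=1$, together with \eqref{eqn:W}, gives the limit.
\end{proof}

\begin{lem}
\label{lem:start}
For small $\gamma>0$ we have $Y_0>0$ and $Y_1<0$. If $\kappa_+<\kappa_c$, then
$X_0>0$ on $(0,\kappa_+]$.
\end{lem}

\begin{proof}
On $(r_+,r_c)$ take $F=\e^{\gamma r_*}$, so that $q_\mp=\pm2kr$. For $\ell=0$ we get
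$I<0<J$, which proves the statements on $X_0$ and $Y_0$. For $\ell=1$ and small $\gamma$
we have $w_i,w_j\ge1$, so $IJ\ge\mu^2(r_c-r_+)^2/4$ by the Cauchy--Schwarz inequality.
As $\gamma\to0$, $c_{ij}$ has a positive limit and $\sin a_+\sin a_c\to0$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:main} and \ref{thm:sharp}}

\subsection{The interval behind the Cauchy horizon}

From now on we scale so that $r_++r_c=1$, and write
\[
\rho=r_-,\quad L=|r_n|=1+\rho,\quad\Pi=\rho L,\quad
\varepsilon=r_+-r_-,\quad\theta=\Pi-r_+r_c .
\]
Then $\Delta=(r+L)(\rho-r)G$ with $G=(r_+-r)(r_c-r)$. We have $H^{-2}=1+\theta$,
$Q^2=H^2\Pi(\Pi-\theta)$ and $G(\rho)=2\rho^2-\theta$. Moreover,
\begin{equation}
\begin{gathered}
k_-=(1+2\rho)\Bigl(1-\frac{\theta}{2\rho^2}\Bigr),\quad
k_n=(1+2\rho)\Bigl(1-\frac{\theta}{2L^2}\Bigr),\\
k_{+,c}=(r_c-r_+)\Bigl(1-\frac{\theta}{2r_{+,c}^2}\Bigr).
\end{gathered}
\label{eqn:k}
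\end{equation}
Thus $\theta\ge0$ if and only if $\kappa_-\le\kappa_n$, and if and only if
$\kappa_+\le\kappa_c$.

On $(r_n,r_-)$ we choose $F$ by $\Delta F'/F=k(\Pi-r)$. This choice is modeled on the
static harmonic functions of the Kastor--Traschen form \cite{KT93} of the metric with
$Q=M$. Since $(\Pi-r)^2-r^4=(r+L)(\rho-r)(G+\theta)$, it gives
\begin{equation}
q_\pm=\pm k+k^2(1+\theta/G).
\label{eqn:q}
\end{equation}
By \eqref{eqn:k} we have $q_-\le2\rho k$ for $k\le\min(k_-,k_n)$. Also
$q_-(r_-)=2\rho k$ at $k=k_-$, and $q_+(r_n)=2kL$ at $k=k_n$.
The estimates we need are collected in the next lemma, which is proved in
Appendices~A.2 and A.3.

\begin{lem}
\label{lem:est}
Suppose that $\gamma_L\ge2\kappa_-$.
\begin{enumerate}
\item[(i)]
Let $\kappa_c<\kappa_-\le\kappa_n$. Then $\rho<\frac17$. If $y>5\eta/2$, then $\chi$ has
two distinct positive roots. If $y\le5\eta/2$, then $k_->1+\theta$ and $\chi(2)\ne0$.
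\item[(ii)]
Let $\kappa_n<\kappa_-$. At $\gamma=\kappa_n$ we have $1<\nu_c<2$ and $X_1>4\sin a_-$.
If $\chi(2)=0$, then $\chi(0)\neq0$ and $X_0(\kappa_n)<-2$.
\end{enumerate}
\end{lem}

\subsection{Existence of a slow singular mode}

\begin{thm}
\label{thm:slow}
If $\gamma_L\ge2\kappa_-$, then there is a singular mode with $\ell\in\{0,1\}$ and
$0<\gamma<\min(\kappa_-,\kappa_n)$.
\end{thm}

\begin{proof}
Lemma~\ref{lem:alt}(i) gives $\kappa_-<2\kappa_+$. By \eqref{eqn:sum} it follows that
$\min(\kappa_-,\kappa_n)<\min(2\kappa_+,3\bk)$. In view of Corollary~\ref{cor:low} and
Lemma~\ref{lem:zero}, it suffices to find a zero of $Y_\ell$ in the stated range such that
$\gamma\ne2\bk$ or $\chi(\lambda)\ne0$. There are three cases.

\smallskip
\emph{Case 1: $\kappa_-\le\kappa_c$.}
Take $\ell=0$ and apply Lemma~\ref{lem:int} on $(r_n,r_-)$. For small $\gamma$ we have
$q_-<0$ and hence $I>0$. As $\gamma\uparrow\kappa_-$, the product $\sin a_-\,I$ has a
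negative limit. So $X_0(\gamma_1)=0$ for some $\gamma_1\in(0,\kappa_-)$.

By Lemma~\ref{lem:start}, $\gamma_1>\kappa_+$ and $Y_0(\kappa_+)=X_0(\kappa_+)>0$.
At $\gamma_1$ we have $\pi<a_+<2\pi$ and $0<a_c<\pi$, so $Y_0(\gamma_1)<0$ by
\eqref{eqn:Y}. This gives a zero below $\kappa_-$, and $\kappa_-\le2\bk$.

\smallskip
\emph{Case 2: $\kappa_c<\kappa_-\le\kappa_n$.}
Suppose first that $y\le5\eta/2$. Take $\ell=1$, so that $\mu=2(1+\theta)$, and take
$\gamma$ slightly smaller than $\kappa_-$. By \eqref{eqn:q} and Lemma~\ref{lem:est}(i),
\[
q_+\ge k+k^2>\mu>2\rho k\ge q_- .
\]
Thus $J<0<I$ and $X_1>0$. Since $\kappa_+\le\kappa_c<\gamma<2\kappa_+$, we also have
$\sin a_+\sin a_c>0$, so $Y_1(\gamma)>0$. Lemma~\ref{lem:start} gives a zero of $Y_1$,
and $\chi(2)\neq0$.

Suppose next that $y>5\eta/2$. Fix $\gamma=2\bk<\kappa_-$ and let $\mu\ge0$ vary. Then
$a_++a_c=4\pi-a_n-a_-$. By \eqref{eqn:tr} the function \eqref{eqn:Y} equals
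$-c_{ij}W_{++}W_{--}$ computed on $(r_n,r_-)$, where $c_{ij}>0$ and $W_{++}<0$.

The zeros of $\mu\mapsto W_{--}$ are the eigenvalues of a Sturm--Liouville problem
\[
(\Pi_0^2\Delta P')'=(\mu-q_0)\Pi_0^2P,
\]
where $q_0$ is a polynomial and $P$ is holomorphic at both ends. Because
$\nu_n,\nu_-<1$, the weight is integrable and $\Pi_0^2\Delta$ vanishes at both ends.
Green's identity therefore shows that these zeros are simple. It also shows that the number
of zeros of an eigenfunction increases strictly as the eigenvalue decreases.
For $\mu\ge0$ a nonzero solution of \eqref{eqn:rad} has at most one zero in $(r_n,r_-)$.
So at most two eigenvalues are nonnegative, and they come from the two positive roots of
$\chi$.

For $\mu>\max q_0$ the solutions $P$ normalized at $r_n$ and at $r_-$ are increasing and
decreasing, respectively, so $W_{--}<0$. After two sign changes we find $W_{--}<0$ at
$\mu=0$ as well. Thus $Y_0(2\bk)<0$, and Lemma~\ref{lem:start} gives a zero of $Y_0$ in
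$(0,2\bk)$.

\smallskip
\emph{Case 3: $\kappa_n<\kappa_-$.}
At $\gamma=\kappa_n$ we have $a_-<\pi$, $a_+<2a_-$ and $\sin a_c<0$. If
$\sin a_+>0$, then $\sin a_+\le2\sin a_-$ by concavity. In either case
$Y_1(\kappa_n)\ge X_1-4\sin a_->0$ by Lemma~\ref{lem:est}(ii). So $Y_1$ has a zero in
$(0,\kappa_n)$, and we are done if $\chi(2)\ne0$.

If $\chi(2)=0$, then $Y_0(\kappa_n)\le X_0+2<0$. So $Y_0$ has a zero in $(0,\kappa_n)$,
and $\chi(0)\ne0$.
\end{proof}

\subsection*{Proof of Theorem~\ref{thm:main}}
The modes of Lemma~\ref{lem:ps} have non-real $\gamma$, so they are singular by
Theorem~\ref{thm:gal}. Hence $\alpha\le\alpha_*\le\gamma_L/2$. This gives $\beta_*<1$ if
$\gamma_L<2\kappa_-$, and Theorem~\ref{thm:slow} gives it otherwise. We then apply
Lemma~\ref{lem:blow} for a sequence $b\downarrow\beta_*$.\qed

\subsection*{Proof of Theorem~\ref{thm:sharp}}
We always have $\alpha<2\kappa_+$. If $\kappa_-<2\kappa_+$, this follows from
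$\alpha<\kappa_-$. Otherwise it follows from $\alpha\le\gamma_L/2$ and
Lemma~\ref{lem:alt}(i). Off the curves \eqref{eqn:curves}, Theorem~\ref{thm:gal} and
Corollary~\ref{cor:low} show that every mode with $\Re\gamma<2\kappa_+$ is singular.
Thus $\alpha_*=\alpha$, and Theorem~\ref{thm:main} bounds the regularity by
$\frac12+\beta$.

For the opposite bound we use the theorem of Hintz and Vasy \cite{HV17}: every solution
with smooth data is in $H^s$ near $\CH$ for
$s<\frac12+\min(\alpha,\gamma_L/2)/\kappa_-$. Here $\gamma_L/2$ is the width of the strip
in which the high-frequency estimate of \cite{D16} holds. The minimum equals $\alpha$ by
Lemma~\ref{lem:ps}.\qed

\section{Example}

We illustrate the results with the lukewarm black holes, for which $Q=M$ and
$0<MH<\frac14$. They correspond to $\theta=0$, or equivalently $y=\eta$. In our units
$H=1$, $\Pi=M$, $\kappa_+=\kappa_c=\sqrt{1-4M}$ and $\kappa_-=\kappa_n=\sqrt{1+4M}$.

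At $\gamma=1$, Eq.~\eqref{eqn:q} gives $q_+\equiv2$. For $\ell=1$ we therefore have
$J=0$ and $Y_1(1)=2\sin^2a_+\ge0$. Lemmas~\ref{lem:zero} and \ref{lem:start} yield a
mode with $\gamma\le1$, so that in general units
\[
\beta\le(1+4MH)^{-1/2}
\]
along the whole family.

Condition (C) does hold for some nearby black holes. For small $\eta$ we have
$\chi(0)<0<\chi(2)$ at $y=\eta$. By Appendix~A we have $\chi(0)>0$ at $y=3\eta$ and
$\chi(2)<0$ at $y=-\eta/2$. So the lukewarm family is flanked by two curves, $\chi(0)=0$
and $\chi(2)=0$. On them $R=\Pi_0P$, with $P$ quadratic, is a mode with $\ell=0$ and
$\ell=1$, respectively. It decays at the rate $2\bk$, which is less than $\kappa_-$ by
\eqref{eqn:kbar}, and yet it is smooth across the Cauchy horizon.

Thus a slowly decaying mode need not be singular. This is why the proof of
Theorem~\ref{thm:slow} uses two angular momenta.

\appendix

\section{Elementary estimates}

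Decimal constants are rounded in the safe direction.

\subsection{Proof of Lemma~\ref{lem:alt}}

Let $z_j=1/r_j$. Since $V_z(z_0)=0$, there are $s>0$ and $\xi,\xi'\in(0,1)$ with
\[
\frac1{z_\pm-z_0}=\frac s2(1\pm\xi),\quad
\frac1{z_0-z_c}=\frac s2(1+\xi'),\quad\frac1{z_0-z_n}=\frac s2(1-\xi').
\]
From $V=Q^2\prod(z-z_j)$ and $2\kappa_j=|V_z(z_j)|$ we obtain
\begin{gather*}
\frac{\gamma_L}{sV_0}=\frac{\sqrt{2+\xi^2+\xi'^2}}2<1,\\
\frac{2\kappa_\pm}{sV_0}=\xi\,\frac{(2\pm\xi)^2-\xi'^2}{(1\pm\xi)^2},\quad
\frac{2\kappa_c}{sV_0}=\xi'\,\frac{(2+\xi')^2-\xi^2}{(1+\xi')^2}.
\end{gather*}
Hence $\kappa_+<\kappa_-$, and $\kappa_c<\kappa_n$ follows from \eqref{eqn:sum}.

If $\xi<2-\sqrt3$, then
\[
\frac{\kappa_-}{\kappa_+}\le\Bigl(\frac{(2-\xi)(1+\xi)}{(2+\xi)(1-\xi)}\Bigr)^2<2 .
\]
If $\xi\ge2-\sqrt3$, then $2\kappa_\pm/(sV_0)>\xi(3\pm\xi)/(1\pm\xi)$. This is larger
than $\frac12$ for the upper sign and at least $1$ for the lower sign. This proves (i),
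and it shows that $\gamma_L\ge2\kappa_-$ forces $\xi<0.268$.

With $x=Q^2z_0^2$ we have $V_0=z_0^2(1-x)/3-H^2$ and $-V_{zz}(z_0)/2=1-2x$. So
\[
Q^2\gamma_L^2\le\tfrac13x(1-x)(1-2x)\le\frac1{18\sqrt3},
\]
which gives the first claim of (ii).

Now let $2\kappa_c<\gamma_L$ and $\xi<0.268$. Then
\[
\frac{2\xi'(2+\xi')^2}{(1+\xi')^2}-0.036<\sqrt{2.072+\xi'^2}.
\]
The left side is increasing. It exceeds $1.58$ at $\xi'=\frac14$ and $2$ at
$\xi'=\frac12$, so $\xi'<\frac14$. It follows that $s(z_+-z_c)>3.177$ and
$s(z_c-z_n)<1.067$. Since $|r_n|<r_c+2r_+$, we get
\[
\frac1{r_+}-\frac1{r_c}>2.97\Bigl(\frac1{r_c}+\frac1{r_c+2r_+}\Bigr),
\]
which implies $6r_+<r_c$.\qed

\subsection{Proof of Lemma~\ref{lem:est}(i)}

For all parameters put $p=\eta\sigma^2=\varepsilon+2\rho r_+$, and note that
$\sigma=1-\varepsilon$. Direct expansion gives
\begin{equation}
y-\eta=\frac{\theta(1-p)}{p\sigma^2},\qquad p(1-p)=4\Pi^2-\theta(1+2\rho)^2 .
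\label{eqn:p}
\end{equation}

In the present case $\theta\ge0$, so $y\ge\eta$. By Lemma~\ref{lem:alt}(ii) we have
$\rho<r_+<\frac17$. From $\varepsilon(r_c-\rho)\le2\rho^2$ we get $\varepsilon<0.0572$,
$p<0.0981$ and $\eta<\frac19$. Let $\nu=2\bk/\kappa_-<1$. By \eqref{eqn:kbar} we have
$y<\tilde\eta=\sqrt{\eta(1+y)}$, and hence $y<0.4$.

Suppose that $y>5\eta/2$. Then $y-\eta>0.6y$, so
\[
c>y(0.2+0.6y),\quad T\ge2-3y,\quad0<2N<0.4y(1-0.6y).
\]
Thus $Tc-2N>y^2(0.84-1.8y)>0$ and $T+c>0$. The discriminant $(T-c)^2+8N$ is positive, so
$\chi$ has two distinct positive roots.

Suppose that $y\le5\eta/2$, and put $x=\sqrt\eta<\frac13$. By \eqref{eqn:kbar} and
$\tilde\eta\ge x$,
\begin{equation}
\nu\le1-\frac{x-y}{1-x+x^2}\le\frac{1-2x+3.5x^2}{1-x+x^2}.
\label{eqn:nu}
\end{equation}
Since $Q^2=H^2\sigma^4\eta(\zeta-\eta)/4$ and $\zeta-\eta\ge1$, we have
\[
\kappa_-Q\ge\frac{h(x)}{\nu},\qquad h(x)=\frac{x(1-2.5x^2)}{2(1+x^2)^{3/2}} .
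\]
The function $h$ is log-concave, with $h(0.195)>0.0834$, $h(0.22)>0.09$ and
$h(\frac13)>0.1$. On $[0.195,0.22]$ we have $\nu\le1-x+2.5x^2\le0.901$. So
$\kappa_-Q<0.0896$ forces $x<0.195$.

In that range
\begin{multline*}
(1-2.5x^2)(1-x+x^2)-(1+0.55x^2)(1-2x+3.5x^2)\\
=x(1-5.55x+3.6x^2-4.425x^3)>0,
\end{multline*}
so $(1-y)/\nu>1+0.55\eta$ by \eqref{eqn:nu}. By \eqref{eqn:p} we have
$\theta\le1.5\eta p/(1-p)<0.06\eta$. Therefore
\[
k_-^2=\frac{(1+\theta)(1-y)^2}{(1+\eta)\nu^2}>(1+\theta)^2 .
\]
Finally $\chi(2)=(4y-c)(2+2\eta-c)-2N>2.9\eta\cdot1.8-\eta>0$.\qed

\subsection{Proof of Lemma~\ref{lem:est}(ii)}

Write $\theta=-2\rho^2\tau$ with $\tau>0$, and fix $k=k_n$.

\smallskip
\emph{Size of the parameters.}
By \eqref{eqn:k} and Lemma~\ref{lem:alt}(ii),
\begin{equation}
(1+2\rho)L\rho(1+\tau)\le\kappa_-Q<0.0896 .
\label{eqn:small}
\end{equation}
Hence $\rho<0.073$, $|\theta|<0.0041$ and $1+2\rho\le k<1.15$. Also
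$r_+r_c\le\rho(1.18-\rho)<0.081$, so $r_+<0.089$.

From $\varepsilon(r_c-\rho)=2\rho^2(1+\tau)$ we first get $\varepsilon<0.22\rho$.
Using $(1+2\rho)L(1-2.22\rho)\ge1$, we improve this to $\varepsilon<0.18\rho$. Thus
$r_c-\rho>0.8408$, $p<0.026$ and $\eta<0.027$. We put
\[
Z=\frac{(1+2\rho)(r_c-\rho)}{2\varepsilon}>\frac{2.67}{\rho}.
\]

Let $x=\rho-r$. Partial fractions give
\[
F^2=(r+L)\,x^{-\nu_-}(x+\varepsilon)^{-e_+}(r_c-r)^{e_c},
\]
where $e_j=\nu_j(1-\theta/r_j^2)>0$ and $\nu_-+e_+=1+e_c$. By \eqref{eqn:k} we have
$1<\nu_c<e_c$ and $1+4\rho\le e_c<1.4$.

Put $F_n^2=\lim_{r\to r_n}F^2/(r+L)$ and $K=\int_{r_n}^{r_-}F^2/F_n^2\,\d r$. We have
$F_n^2\le2^{e_c}(1+2\rho)^{-1-e_c}$. Restricting the integral to $x\le2\rho$, where
$r+L\ge1$, and substituting $s=x/(x+\varepsilon)$, we obtain
\begin{equation}
K\ge(1+2\rho)Z^{e_c}\int_0^{0.9}s^{-\nu_-}(1-s)\,\d s .
\label{eqn:K}
\end{equation}
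Lemma~\ref{lem:int} and \eqref{eqn:W} give
\begin{equation}
X_\ell(\kappa_n)=\frac{\pi\sin a_-\,(2kL-\mu)\,w_n(r_-)}{2k^2L^4}
\int_{r_n}^{r_-}(\mu-q_-)\frac{F^2}{F_n^2}\,w_n\,\d r .
\label{eqn:X}
\end{equation}

\smallskip
\emph{The case $\ell=1$.}
Here $2kL-\mu\ge6\rho$, $\mu-q_->1.82$ and $2k^2L^4<3.51$. By \eqref{eqn:w} we have
$w_n\ge1$, and \eqref{eqn:K} gives $K\ge0.495Z$. Hence $X_1>12\sin a_-$.

\smallskip
\emph{Location of the curve $\chi(2)=0$.}
We have $\eta-1<y<\eta$, and $N>0$ on this range. Recall that
$\chi(2)=(4y-c)(2+2\eta-c)-2N$. The factor $4y-c=3y-y^2+\eta(2+y)$ increases with $y$.
It is negative for $y\le-\eta$, so that $\chi(2)<0$ there. For $-\eta\le y\le-\eta/2$,
\[
\chi(2)\le(0.5\eta-0.75\eta^2)(2+5\eta)-\eta(1+1.5\eta-3\eta^2)<0 .
\]

From now on let $\chi(2)=0$. Then $-\eta/2<y<\eta$. In this range $c<0<T$, so
$\chi(0)<0$. By \eqref{eqn:p},
\[
2\rho^2\tau(1-p)<1.5p^2,\qquad p(1-p)\le4\Pi^2(1+0.6\tau).
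\]
Hence $\tau<13\rho^2L^4(1+0.6\tau)^2$. Combining this with \eqref{eqn:small} gives first
$\tau<0.105$ and then $\tau<1.3\rho$. It follows that $k<1.001(1+2\rho)$ and
$\nu_-\ge(1+\tau)^{-1}>0.91$. By \eqref{eqn:q} and \eqref{eqn:K},
\begin{equation}
q_-\ge k\,\frac{2\rho-\tau}{1+\tau}>0.6\rho k,\qquad
K\sin a_->2.8(1+2\rho)Z^{1+4\rho}.
\label{eqn:qmin}
\end{equation}

\smallskip
\emph{A lower bound for $w_n$ when $\ell=0$.}
By \eqref{eqn:w} the function $w_n$ decreases, and $g=-\Delta w_n'/w_n$ satisfies
\[
g'+\frac{2k(\Pi-r)g-g^2}{\Delta}=q_-\le2\rho k,\quad g(r_n)=0,\quad g'(r_n)=\rho k .
\]
We compare $g$ with $\bar g=c_1BS$, where
\[
c_1=2.4\rho,\quad B=r+L,\quad S=\sqrt{x(x+\varepsilon)} .
\]
With $A=2k/(r_c-r)$, the left side of the equation evaluated on $\bar g$ equals
\[
c_1\Bigl[S+\frac{A(x+\rho^2)-B(x+\varepsilon/2)}{S}\Bigr]-\frac{c_1^2B}{r_c-r}.
\]

We have $A\ge2B$ because $B(r_c-r)\le1$. Also
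$2\rho^2/\varepsilon=(r_c-\rho)/(1+\tau)>0.767$. So the numerator in the bracket is at
least
\[
(A-B)\bigl(x+\tfrac\varepsilon2-0.466\cdot\tfrac\varepsilon2\bigr)\ge0.88(A-B)S,
\]
where we used $(x+\varepsilon/2)^2=S^2+(\varepsilon/2)^2$ and the Cauchy--Schwarz
inequality. Put $t=1-2\rho+x$. Then $S\ge x$, $A\ge2k/t$ and $B=2-t$, so the bracket is at
least
\[
1.88t+\frac{1.76k}{t}-2.76+2\rho\ge3.638\sqrt k-2.76+2\rho>0.877+5.5\rho .
\]
On the other hand, $B/(r_c-r)<1.364$ gives
\[
\frac{2\rho k}{c_1}+\frac{c_1B}{r_c-r}<0.835+4.95\rho .
\]
Thus $\bar g$ is a strict supersolution. Since $\bar g'(r_n)>\rho k$, we conclude that
$g\le\bar g$. Integration yields
\[
-\log w_n(r_-)\le\frac{2.4\rho}{0.84}\int_0^{1+2\rho}\frac{\d x}{S}
\le2.86\rho\log\Bigl(\frac{4(1+2\rho)}{\varepsilon}+2\Bigr)\le2.86\rho\log(9.6Z).
\]

\smallskip
\emph{Conclusion.}
We insert this bound and \eqref{eqn:qmin} into \eqref{eqn:X}, using $w_n\ge w_n(r_-)$
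and $(1+2\rho)/L^3>0.927$. The result is
\[
-X_0(\kappa_n)\ge4.8\rho\,Z^{1-1.72\rho}\,9.6^{-5.72\rho}
\ge4.8\cdot2.67\Bigl(\frac{\rho}{2.67}\Bigr)^{1.72\rho}9.6^{-5.72\rho}.
\]
The last expression decreases in $\rho$ and exceeds $3$ at $\rho=0.073$.\qed

\begin{thebibliography}{99}

\bibitem{BY10}
D.~Bl\'azquez-Sanz and K.~Yagasaki,
Analytic and algebraic conditions for bifurcations of homoclinic orbits I:
Saddle equilibria, arXiv:1009.0977.

\bibitem{CCDHJ18}
V.~Cardoso, J.\,L.~Costa, K.~Destounis, P.~Hintz and A.~Jansen,
Quasinormal modes and strong cosmic censorship,
\textit{Phys. Rev. Lett.} \textbf{120} (2018), 031103.

\bibitem{CT22}
M.~Casals and R.~Teixeira da Costa,
Hidden spectral symmetries and mode stability of subextremal Kerr(-de Sitter) black holes,
\textit{Comm. Math. Phys.} \textbf{394} (2022), 797--832.

\bibitem{CLMR13}
A.~Castro, J.\,M.~Lapan, A.~Maloney and M.\,J.~Rodriguez,
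Black hole scattering from monodromy,
\textit{Class. Quantum Grav.} \textbf{30} (2013), 165005.

\bibitem{DS18}
M.~Dafermos and Y.~Shlapentokh-Rothman,
Rough initial data and the strength of the blue-shift instability on cosmological
black holes with $\Lambda>0$, arXiv:1805.08764.

\bibitem{DERS18}
O.\,J.\,C.~Dias, F.\,C.~Eperon, H.\,S.~Reall and J.\,E.~Santos,
Strong cosmic censorship in de Sitter space, arXiv:1801.09694.

\bibitem{DRS18}
O.\,J.\,C.~Dias, H.\,S.~Reall and J.\,E.~Santos,
Strong cosmic censorship: taking the rough with the smooth,
\textit{J. High Energy Phys.} 10 (2018), 001.

\bibitem{D16}
S.~Dyatlov, Spectral gaps for normally hyperbolic trapping,
\textit{Ann. Inst. Fourier} \textbf{66} (2016), 55--82.

\bibitem{G26}
S.~Gurriaran, Non-linear instability of the Kerr Cauchy horizon near $i_+$,
arXiv:2603.17911.

\bibitem{H25}
P.~Hintz, Quasinormal modes of near-extremal Reissner--Nordstr\"om--de Sitter spacetimes,
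arXiv:2504.01734.

\bibitem{HV17}
P.~Hintz and A.~Vasy,
Analysis of linear waves near the Cauchy horizon of cosmological black holes,
\textit{J. Math. Phys.} \textbf{58} (2017), 081509.

\bibitem{KT93}
D.~Kastor and J.~Traschen, Cosmological multi-black-hole solutions,
\textit{Phys. Rev. D} \textbf{47} (1993), 5370--5375.

\bibitem{K76}
T.~Kato, \textit{Perturbation Theory for Linear Operators}, 2nd ed., Springer, 1976.

\bibitem{LO17}
J.~Luk and S.-J.~Oh,
Proof of linear instability of the Reissner--Nordstr\"om Cauchy horizon under scalar
perturbations, \textit{Duke Math. J.} \textbf{166} (2017), 437--493.

\bibitem{LS26}
J.~Luk and J.~Sbierski,
The formation of a weak null singularity in the interior of generic rotating black holes,
arXiv:2604.04877.

\bibitem{M21}
F.\,S.~Miguel, Interior quasinormal modes and strong cosmic censorship, arXiv:2012.10455.

\bibitem{NMLC19}
F.~Novaes, C.~Marinho, M.~Lencs\'es and M.~Casals,
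Kerr--de Sitter quasinormal modes via accessory parameter expansion, arXiv:1811.11912.

\bibitem{P68}
R.~Penrose, Structure of space-time, in \textit{Battelle Rencontres},
Benjamin, 1968, 121--235.

\bibitem{SZ97}
A.~S\'a Barreto and M.~Zworski, Distribution of resonances for spherical black holes,
\textit{Math. Res. Lett.} \textbf{4} (1997), 103--121.

\bibitem{VS03}
M.~van der Put and M.\,F.~Singer,
\textit{Galois Theory of Linear Differential Equations}, Springer, 2003.

\end{thebibliography}

\end{document}
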